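\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}
\numberwithin{equation}{subsection}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[equation]{Hypothesis}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\frako}{\mathfrak{o}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Kbar}{\overline{K}}
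\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\ur}{\mathrm{ur}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sw}{Sw}

\begin{document}

\title{A finiteness theorem for $\ell$-adic local systems on $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a hyperbolic curve over a finite extension $K$ of $\QQ_p$, and let $\ell \neq p$. We show that one finite \'etale cover removes the wild ramification along the special fiber of all Galois-invariant $\ell$-adic local systems of a given rank on $X_{\Kbar}$. There is no restriction on the coefficient field, on $p$, or on the reduction of $X$. We deduce an analogue over $K$ of the finiteness theorem of Deligne and Lafforgue, and a uniform version of Grothendieck's monodromy theorem on varieties of any dimension.
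\end{abstract}

\maketitle

Let $\ell$ and $p$ be distinct primes. On a smooth variety over a finite field of characteristic $p$, there are up to twist only finitely many irreducible $\Ql$-local systems of given rank and bounded ramification. For curves this follows from the Langlands correspondence \cite{lafforgue}, and in general it is a theorem of Deligne \cite{esnault-kerz}. It is natural to ask what becomes of this statement over a finite extension $K$ of $\QQ_p$. In rank one, the answer is part of class field theory: the geometric part of the abelian fundamental group of a smooth proper $K$-variety is finite modulo a free part, which for a curve comes from the loops in the dual graph of the reduction \cite{saito, yoshida}.

In this paper we answer the question for curves, in every rank. Let $X$ be a hyperbolic curve over $K$. Call a continuous representation of $\pi_1(X_{\Kbar})$ \emph{$K$-invariant} if its isomorphism class is fixed by $\Gal(\Kbar/K)$; this is the case if it comes from a local system on $X$. Our main result (Theorem~\ref{T:cover}) is that \emph{for each $n$, there is a single finite \'etale cover of $X_{\Kbar}$ on which every $K$-invariant representation into $\GL_n(\overline{\FF}_\ell)$ extends to a local system on the stable model.} It follows that \emph{the $K$-invariant representations into $\GL_n(\Ql)$ are finite in number up to local equivalence} (Theorem~\ref{T:finite}). Here two representations are locally equivalent if they have the same character on the decomposition group of every point of the Berkovich curve over $\CC_p$. As in rank one, this relation is needed because of the loops in dual graphs (Example~\ref{exa:mumford}). We also obtain a uniform monodromy theorem for the stalks of geometrically irreducible local systems on a smooth $K$-variety of any dimension (Theorem~\ref{T:monodromy}).

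The earlier results in higher rank that we know of, over fields of characteristic $0$, bound the coefficients. Litt \cite{litt} proved that over a finitely generated field of characteristic $0$, there are finitely many semisimple arithmetic representations of given rank with values in a fixed finite extension of $\QQ_\ell$. Over $p$-adic fields, Krishnamoorthy--Yang--Zuo \cite{kyz} and Liu--Yang \cite{liu-yang} proved finiteness theorems for log crystalline local systems, assuming good reduction and a fixed $p$-adic coefficient field. With a fixed finite field in place of $\overline{\FF}_\ell$, our main result would be immediate, as $\pi_1(X_{\Kbar})$ is finitely generated. The difficulty is that finite subgroups of $\GL_n(\overline{\FF}_\ell)$ have arbitrarily large Sylow $p$-subgroups, so no bound on the wild ramification is available at the outset. Such a bound is a hypothesis in \cite{esnault-kerz} and in the construction of taming covers by Esnault--Srinivas \cite{esnault-srinivas}.

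The main step is to show, for $X$ proper, that the covers defined by these representations acquire stable reduction over one finite extension of $K$, although their degrees are unbounded (Theorem~\ref{T:stable}). The field of stable reduction of a Galois cover has been studied by Raynaud \cite{raynaud} and Obus \cite{obus} for groups with cyclic Sylow $p$-subgroups, and we follow them in focusing on the tails of the stable reduction. We first bound the different of the cover, using a theorem of Tate and a maximum principle. An argument in the style of Fontaine \cite{fontaine} turns this into a bound on the ramification of the field of stable reduction. To bound its degree, we use Frobenius twists of the coefficients to make each tail visible in the cohomology of a local system of bounded rank.

\section{Ramification in bounded rank}

This section contains the lemmas on finite groups, local fields, and sheaves in characteristic $p$ that we will need. None of them involves the curve $X$.

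\subsection{Conventions}

\begin{defn}
Throughout, $K$ is a finite extension of $\QQ_p$ with ring of integers $\frako_K$, uniformizer $\varpi$, ramification index $e_K$, and residue field $\FF_q$. Let $k$ be the residue field of $\Kbar$, and normalize the valuation $v$ on $\CC_p$ by $v(p)=1$. Let $\breve{K}$ be the completion of the maximal unramified extension $K^{\ur}$, with ring of integers $\breve{\frako}$. Write $G_K \supset I_K \supset I_K^w$ for the absolute Galois group and its inertia and wild inertia subgroups, $G_K^u$ for the ramification groups in the upper numbering, and $\chi$ for the $p$-adic cyclotomic character.

Fix a prime $\ell \neq p$ and put $\FF := \overline{\FF}_\ell$. Representations of profinite groups are continuous; over $\FF$ they thus have finite image. Curves over $K$ are smooth and geometrically connected.
\end{defn}

\begin{lemma} \label{L:small}
For each $B$, there is a finite extension $K'/K$ with the following properties.
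\begin{enumerate}
\item[(a)] Every open subgroup of $G_K$ of index at most $B$ contains $G_{K'}$.
\item[(b)] Every open subgroup of $I_K$ of index at most $B$ which is normal in $G_K$ contains $I_{K'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the compositum of the finitely many extensions of degree at most $B$; this gives (a). A Frobenius lift gives a decomposition $G_K = I_K \rtimes \widehat{\ZZ}$. For $J$ as in (b), apply (a) to $J \rtimes \widehat{\ZZ}$.
\end{proof}

\subsection{Finite \texorpdfstring{$p$}{p}-groups}

Recall that a finite $p$-subgroup $Q$ of $\GL_N(\FF)$ consists of monomial matrices in a suitable basis. Its diagonal elements then form a normal abelian subgroup of index dividing $N!$. The next lemma is false in characteristic $0$, already for $N=1$.

\begin{lemma} \label{L:detect}
For each $N$, there is an integer $N' = N'(N,p,\ell)$ with the following property. If $Q$ is a finite $p$-subgroup of $\GL_N(\FF)$ and $P$ is a proper normal subgroup of $Q$, then $M^P \neq M^Q$ for some representation $M$ of $\GL_N(\FF)$ over $\FF$ of dimension at most $N'$.
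\end{lemma}
\begin{proof}
Let $\varepsilon\colon Q/P \to \FF^\times$ be a nontrivial character. It suffices to find $M$ whose restriction to $Q$ contains $\varepsilon$. Choose a basis of $V = \FF^N$ in which $Q$ is monomial, and let $A \subseteq Q$ be the subgroup of diagonal matrices. The diagonal entries $t_1,\dots,t_N$ generate the character group of $A$, so $\varepsilon|_A = \prod_i t_i^{a_i}$ for some integers $a_i$.

The closure of $\{\ell^j : j \geq 0\}$ in $\ZZ_p^\times$ contains $1 + p^b \ZZ_p$ for some $b = b(p,\ell) \geq 1$. We may therefore write
\[
a_i \equiv r_i + \ell^{j_i} \pmod{\#A}, \qquad 0 \leq r_i < p^b, \quad j_i \geq 0.
\]
Let $V^{[j]}$ be the representation obtained by raising matrix entries to the power $\ell^j$. Then
\[
M_1 := \bigotimes_{i=1}^N \left(V^{\otimes r_i} \otimes V^{[j_i]}\right)
\]
has dimension at most $N^{Np^b}$, and $M_1|_A$ contains $\varepsilon|_A$. In $M_2 := \End(V)^{\otimes N}$, the $Q$-orbit of the tensor product of the diagonal matrix units spans a copy of $\FF[Q/A]$. Hence $(M_1 \otimes M_2)|_Q$ contains $\Ind_A^Q (M_1|_A)$, which contains $\varepsilon$.
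\end{proof}

\subsection{Local Galois groups}

\begin{lemma} \label{L:inertia}
For each $N$ and $u > 0$, there is a finite extension $K'/K$ with the following property. Let $H$ be an extension of $G_K$ by a finite $p$-group $P$, and let $\alpha$ be a representation of $H$ over $\FF$ of dimension at most $N$. If the induced map $G_K \to \alpha(H)/\alpha(P)$ kills $G_K^u$, then it kills $I_{K'}$.
\end{lemma}
\begin{proof}
In this proof, ``bounded'' means bounded in terms of $K,\ell,N,u$. Let $Q_0$ and $Q_1$ be the images under $\alpha$ of the preimages of $I_K$ and $I_K^w$. Then $Q_1$ is a $p$-group and $Q_0 = Q_1 \rtimes \langle \tau \rangle$ with $\tau$ of order prime to $p$. Conjugation by a Frobenius lift raises elements of $Q_0/Q_1$ to the $q$-th power. As all complements to $Q_1$ are conjugate, $\tau$ is conjugate to $\tau^q$. The eigenvalues of $\tau$ thus have order dividing $q^{N!}-1$, and its unipotent part has order at most $\ell N$. Hence $[Q_0:Q_1]$ is bounded.

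Suppose first that $P = 1$. The $N!$-th powers in $Q_1$ generate an abelian subgroup $A$ which is normal in $\alpha(G_K)$. The stabilizer of a weight space of $A$ is $G_{K_1}$ for one of the finitely many extensions $K_1/K$ of degree at most $N$. The determinant of this weight space is a character of $G_{K_1}$ of bounded conductor, so by local class field theory it has bounded order on $I_{K_1}$. Since $A \subseteq \alpha(I_{K_1})$, each weight of $A$ has bounded order. Thus $Q_1$ has bounded exponent and, being monomial, bounded order. Therefore $Q_0$ has bounded order, and Lemma~\ref{L:small}(b) applies.

In general, apply the previous case to the representations $M^{\alpha(P)}$ of $G_K$, for $M$ as in Lemma~\ref{L:detect}. After replacing $K$ with a fixed finite extension, $I_K$ acts trivially on all of them. By Lemma~\ref{L:detect}, we then have $Q_1 = \alpha(P)$. Hence $Q_0/\alpha(P)$ has bounded order, and we apply Lemma~\ref{L:small}(b) again.
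\end{proof}

\begin{lemma}[Tate] \label{L:tate}
For each $N$, there is an integer $c_0 \geq 0$ such that for all $d \in \{1,\dots,N\}$ and $\lambda \in \CC_p^\times$, some $\sigma \in I_K$ satisfies $v(\sigma(\lambda) - \chi(\sigma)^d \lambda) \leq v(\lambda) + c_0$.
\end{lemma}
\begin{proof}
By \cite[\S 3.3, Theorem~2]{tate} over $\breve{K}$, the continuous cohomology of $I_K$ with coefficients in $\CC_p(-d)$ vanishes in degrees $0$ and $1$. The coboundary map from $\CC_p(-d)$ to the Banach space of continuous $1$-cocycles is thus a continuous bijection. Its inverse is bounded by the open mapping theorem.
\end{proof}

The following is a variant of the argument of \cite[\S 1]{fontaine}, using the description of ramification groups by connected components as in \cite{abbes-saito}.

\begin{lemma} \label{L:fontaine}
Let $A$ be a complete noetherian local $\breve{\frako}$-algebra with residue field $k$, and let $L/\breve{K}$ be a finite Galois extension. Let $\xi\colon A \to \frako_L$ be a local $\breve{\frako}$-homomorphism such that $\widehat{\Omega}_{A/\breve{\frako}} \otimes_{A,\xi} \frako_L$ is killed by $p^c$. Then $\sigma \circ \xi = \xi$ for all $\sigma \in \Gal(L/\breve{K})^{2ce_K}$.
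\end{lemma}
\begin{proof}
Write $A = \breve{\frako}[[x_1,\dots,x_s]]/\mathfrak{a}$ and view $\xi$ as a point of the open unit polydisc. For a vector $\delta$, let $v(\delta)$ be the least valuation of its entries. By hypothesis, the gradients at $\xi$ of the elements of $\mathfrak{a}$ span a submodule containing $p^c \frako_L^s$. By Taylor expansion,
\begin{equation} \label{eq:taylor}
c < v(\delta) < \infty \quad \Longrightarrow \quad v(h(\xi + \delta)) \leq v(\delta) + c \ \text{ for some } h \in \mathfrak{a}.
\end{equation}

Let $\varpi_L$ be a uniformizer of $L$, with Eisenstein polynomial $\Phi$. Choose $x(T) \in (T\breve{\frako}[T])^s$ with $x(\varpi_L) = \xi$, and put $\delta(T) := x(T) - \xi$. For $h \in \mathfrak{a}$, the series $h(x(T))$ is divisible by $\Phi(T)$ in $\breve{\frako}[[T]]$.

Take $\sigma \neq 1$ as in the statement, and put $r_0 := v(\sigma(\varpi_L) - \varpi_L)$. On the disc $v(T - \varpi_L) \geq r_0$, we have by \cite[IV, \S 3, Lemma~3]{serre}
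\[
v(\Phi(T)) \geq \sum_{\tau \in \Gal(L/\breve{K})} \min\{v(\tau(\varpi_L) - \varpi_L), r_0\} \geq 2c + 1/e_K.
\]
By \eqref{eq:taylor}, $v(\delta(T))$ takes no value in the interval $(c, c+1/e_K)$ on this disc. Now the infimum of $v(\delta(T))$ over $v(T - \varpi_L) \geq r$ is continuous in $r$, tends to $\infty$ with $r$, and is attained for rational $r$. It therefore exceeds $c$ for all $r \geq r_0$. In particular, $\delta := \sigma(\xi) - \xi = \delta(\sigma(\varpi_L))$ satisfies $v(\delta) > c$. Since $\mathfrak{a}$ vanishes at $\sigma(\xi)$, \eqref{eq:taylor} forces $\delta = 0$.
\end{proof}

\subsection{Symmetries of wildly ramified sheaves}

\begin{defn}
Let $U$ be the complement of $\nu$ points in $\PP^1_k$, and let $\calN$ be a lisse $\FF$-sheaf on $U$. We use the \emph{breaks} and \emph{Swan conductors} of $\calN$ at these points as in \cite[Chapter~1]{katz}. Swan conductors are integers; let $\Sw(\calN)$ be their sum. The Grothendieck--Ogg--Shafarevich formula reads
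\begin{equation} \label{eq:gos}
\chi_c(U, \calN) = (2-\nu) \rank(\calN) - \Sw(\calN).
\end{equation}
\end{defn}

The next lemma combines an argument from \cite[\S 4.1]{katz} with the Fourier transform \cite{laumon}.

\begin{lemma} \label{L:symmetry}
Suppose that $\nu \in \{1,2\}$, that $\rank(\calN), \Sw(\calN) \leq B$, and that $\calN$ has a break greater than $2-\nu$. Then the group of $k$-automorphisms of $U$ preserving the isomorphism class of $\calN$ has order at most $2B^5$.
\end{lemma}
\begin{proof}
Identify $U$ with $\AAA^1$ or $\GG_m$. A subgroup of index at most $2$ consists of maps $z \mapsto az+b$. Consider such a map with $a \neq 1$; after a translation we may assume that $b=0$. Let $m$ be the order of $a$. Choose an irreducible constituent $\calN_0$, with positive Swan conductor, of the local monodromy representation at $0$ or $\infty$. Its class is fixed by a subgroup $\mu_{m'} \subseteq \mu_m$ of index at most $B$. As $\mu_{m'}$ is cyclic, $\calN_0$ descends along $z \mapsto z^{m'}$, so $m'$ divides its Swan conductor. Hence $m \leq B^2$, and the multipliers $a$ form a group of order at most $B^2$.

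It remains to bound the group $\Theta$ of translations when $\nu = 1$. Let $\calL$ be a nontrivial Artin--Schreier sheaf, and let $t$ be an indeterminate. The breaks of $\calN \otimes \calL(tz)$ at $\infty$ are the numbers $\max\{s,1\}$, for $s$ running over the breaks of $\calN$. Indeed, this can fail for only finitely many values of the parameter in $\overline{k(t)}$; these are permuted by $\Aut(\overline{k(t)}/k)$, and so lie in $k$. By \eqref{eq:gos},
\[
V := H^1_c(\AAA^1_{\overline{k(t)}}, \calN \otimes \calL(tz))
\]
has dimension $\sum_s \max\{s-1,0\}$, which lies between $1$ and $B$. For $b \in \Theta$, we have $V \cong V \otimes \calL(bt)$ as representations of the Galois group of $k(t)$. A subgroup $\Theta_0$ of index at most $B$ thus fixes an irreducible constituent $V_0$ of $V$. The distinct characters $\calL(bt)$ for $b \in \Theta_0$ all embed into $\End(V_0)$, so $\#\Theta_0 \leq B^2$ and $\#\Theta \leq B^3$.
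\end{proof}

\section{Stable reduction of invariant covers}
\label{sec:stable}

We now study the covers attached to $K$-invariant representations over $\FF$, with the aim of controlling their stable models independently of the representation.

\begin{hypothesis} \label{H:proper}
Until \S\ref{subsec:cover}, let $X$ be a proper curve of genus $g \geq 2$ over $K$, with a point $x_0 \in X(K)$ and a stable model $\calX_0$ over $\frako_K$. Put $\Delta := \pi_1(X_{\Kbar}, x_0)$. Fix an integer $n$ and a set $\calS$ of $K$-invariant representations of $\Delta$ over $\FF$ of dimension at most $n$. Put $N := n^2$, and let $\rho$ denote an element of $\calS$.

A constant or a finite extension of $K$ is \emph{uniform} if it does not depend on $\rho$. To \emph{enlarge $K$} is to replace it with a uniform finite extension while keeping the same set $\calS$.
\end{hypothesis}

\subsection{Stable models}

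\begin{defn} \label{D:cover}
Put $G := \rho(\Delta)$ and let $f\colon (Y,y_0) \to (X,x_0)$ be the corresponding pointed $G$-cover. Since $\ker \rho$ is stable under $G_K$, the pointed cover descends uniquely to $K$. The group $\Pi := G \rtimes G_K$, which is a quotient of $\pi_1(X)$, acts on $Y_{\Kbar}$.

Let $R$ be the $\FF$-span of $G$ in the matrix algebra. Each $\sigma \in G_K$ acts on $G$ as conjugation by some matrix, so its action extends linearly to $R$. Letting $G$ act by left multiplication, we obtain a representation $\alpha\colon \Pi \to \GL(R)$ of dimension at most $N$ which is faithful on $G$. We also regard $R$ as a local system on $X$.

Let $\calY$ be the stable model of $Y_{\Kbar}$. The group $\Pi$ acts on $\calY$, and $G$ acts faithfully on the special fiber $\calY_k$ \cite[Theorem~1.11]{deligne-mumford}. The map $f$ extends to $f\colon \calY \to \calX_0$ \cite[Proposition~4.4]{liu-lorenzini}, and $\calX := \calY/G$ is a semistable model of $X_{\Kbar}$ \cite[Proposition~10.3.48]{liu}. The dual graph of $\calX_k$ arises from that of $\calX_{0,k}$ by subdividing edges and attaching trees. We call the components of $\calX_k$ which are contracted in $\calX_0$ \emph{new}; each is a copy of $\PP^1_k$.
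\end{defn}

\begin{lemma} \label{L:free}
Let $W$ be a connected component of the smooth locus of $\calY_k$. Let $D$ be its stabilizer in $G$, and let $P$ be the kernel of the action of $D$ on $W$. Then $P$ is a $p$-group and $D/P$ acts freely on $W$. Moreover, no element of $G$ exchanges the two branches at a node.
\end{lemma}
\begin{proof}
Suppose that $\gamma \neq 1$ fixes a closed point of $W$, and let $t$ be a coordinate on its residue disc. As $G$ acts freely on $Y_{\Kbar}$, the series $\gamma(t) - t$ has no zero, so it is its constant term times a unit. It therefore reduces to $0$, and $\gamma \in P$. The automorphisms of a residue disc with trivial reduction form a group filtered by $\FF_p$-vector spaces, so $P$ is a $p$-group. Finally, suppose that $\gamma$ exchanges the ends of an annulus with coordinate $t$. Then $\log|\gamma(t)/t - 1|$ has different slopes at the two ends, so $\gamma$ has a fixed point, which is impossible.
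\end{proof}

\subsection{The different}

\begin{defn}
The natural map $f^* \omega_{\calX_0} \to \omega_{\calY}$ of relative dualizing sheaves is an isomorphism on the generic fiber. Let $E$ be its divisor. It is effective, because $\omega_{\calX_0}$ is \'etale locally generated by forms $dt/t$, and these are regular at the generic points of $\calY_k$. For $W$ as in Lemma~\ref{L:free}, let $E_W$ be the multiplicity of $E$ along $W$, normalized so that the divisor of $p$ has multiplicity $1$.
\end{defn}

\begin{prop} \label{P:different}
There is a uniform integer $c$ such that $E_W \leq c$ for all $W$.
\end{prop}
\begin{proof}
Choose $W$ to maximize $E_W$. The divisor $E - E_W \operatorname{div}(p)$ is antieffective and its support does not contain $W$, so $E$ has degree at most $0$ on the closure of $W$. Since $\omega_{\calY}$ is ample, $W$ is not contracted by $f$.

Choose a general closed point of $W$, with residue disc $B'$. Its image is a smooth point of $\calX_{0,k}$, whose residue disc $B$ has a coordinate $t$ over $\breve{K}$. The map $B' \to B_{\CC_p}$ is a Galois cover with group $P$. For $a$ a positive integer, let $B_a$ be the disc $v(t) \geq a$ over $\CC_p$. We claim that $R$ is trivial on $B_c$ for some uniform $c$. This suffices. Indeed, let $t'$ be a coordinate on $B'$. A section over $B_c$ is given by a function $t' = \psi(t)$ bounded by $1$, so $v(\psi'(0)) \geq -c$. On the other hand, $dt/dt'$ has valuation $E_W$ at every point of $B'$.

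By Kummer theory, $H^1(B_a, \mu_{p^e})$ is the group of units $h$ on $B_a$ with $h(0)=1$, modulo $p^e$-th powers. Such a unit satisfies $v(h-1) > 2$ on $B_{a+2}$. In particular, every $\ZZ/p\ZZ$-cover of $B_a$ splits over $B_{a+2}$. Now $P$ has a normal abelian subgroup of index dividing $p^N$. Applying the last observation $N$ times, we see that $R$ has abelian monodromy on $B_a$ for $a := 2N+1$.

Thus $R|_{B_a}$ is a sum of characters $\theta$, which we view as elements of $H^1(B_a, \ZZ/p^e\ZZ)$ for some $e$ depending on $\rho$. They are permuted by $I_K$, since $R$ and the disc are defined over $\breve{K}$. Fix a primitive $p^e$-th root of unity in $\CC_p$, and let $h_\theta$ be a unit representing $\theta$. On $B_{a+2}$, write
\[
\log h_\theta = \sum_{j \geq 1} \lambda_{\theta,j} (t/p^{a+2})^j, \qquad v(\lambda_{\theta,j}) \geq 0.
\]
For $\sigma \in I_K$, the units $\sigma(h_\theta)$ and $h_{\sigma \theta}^{\chi(\sigma)}$ agree modulo $p^e$-th powers, so
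\[
\sigma(\lambda_{\theta,j}) \equiv \chi(\sigma) \lambda_{\sigma\theta,j} \pmod{p^e}.
\]
Suppose that $m := v(\lambda_{\theta,j}) < e$. Then $v(\lambda_{\theta',j}) = m$ for all $\theta'$ in the orbit of $\theta$, which has some size $d \leq N$. The product $\lambda$ of these $d$ coefficients satisfies
\[
v(\sigma(\lambda) - \chi(\sigma)^d \lambda) \geq v(\lambda) + e - m \qquad (\sigma \in I_K).
\]
By Lemma~\ref{L:tate}, $e - m \leq c_0$. Hence $v(\lambda_{\theta,j}) \geq e - c_0$ for all $\theta$ and $j$. For $c := a + c_0 + 4$, we then have $v(\log h_\theta) \geq e+2$ on $B_c$, and $\exp(p^{-e} \log h_\theta)$ is a $p^e$-th root of $h_\theta$ there. This proves the claim.
\end{proof}

\subsection{The conductor}

\begin{prop} \label{P:conductor}
There is a uniform $u>0$ such that $G_K^u$ acts trivially on $\calY_k$ and fixes every point of $Y(\Kbar)$ lying over $X(K^{\ur})$. Moreover, after enlarging $K$, the group $I_K$ acts trivially on $G$ and on $R$.
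\end{prop}
\begin{proof}
Let $y_1 \in Y(\Kbar)$ lie over $x_1 \in X(K^{\ur})$. Choose a finite Galois extension $L/\breve{K}$ over which $\calY$ and $y_1$ are defined. Consider the Deligne--Mumford stack, locally of finite type over $\breve{\frako}$, which classifies stable curves equipped with a morphism to $\calX_0$ and two sections lying over the closures of $x_0$ and $x_1$. (The sections may meet each other or the nodes.) Let $A$ be its universal deformation ring at the special fiber of $(\calY, f, y_0, y_1)$. This quadruple defines a homomorphism $\xi\colon A \to \frako_L$.

We bound the exponent of $\widehat{\Omega}_{A/\breve{\frako}} \otimes \frako_L$, working over $\frako_L$. The maps $\Omega_{\calX_0} \to \omega_{\calX_0}$ and $\Omega_{\calY} \to \omega_{\calY}$ are injective, and the cokernel of the first is killed by $p^a$ for some $a$ depending only on $\calX_0$. The cotangent complex $\mathbb{L}_f$ is the cone of $Lf^* \Omega_{\calX_0} \to \Omega_{\calY}$. By Proposition~\ref{P:different}, $H^0(\mathbb{L}_f) = \Omega_{\calY/\calX_0}$ is killed by $p^{a+c}$. Also, $H^{-1}(\mathbb{L}_f) = \ker(f^* \Omega_{\calX_0} \to f^* \omega_{\calX_0})$ is killed by $p^a$.

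Let $J$ be a finite $\frako_L$-module. The deformations of $(\calY,f)$ over $\frako_L \oplus J$ form the module $\Ext^1(\mathbb{L}_f, \calO_{\calY} \otimes J)$ \cite[III.1.2.3]{illusie}, which is killed by $p^{2a+c}$. For the trivial deformation, the lifts of $y_i$ form the module $\Hom(y_i^* \Omega_{\calY/\calX_0}, J)$, which is killed by $p^{a+c}$. Thus $p^{4a+3c}$ kills $\Hom(\widehat{\Omega}_{A/\breve{\frako}} \otimes \frako_L, J)$ for all $J$, and hence kills $\widehat{\Omega}_{A/\breve{\frako}} \otimes \frako_L$.

Put $u := 2(4a+3c)e_K$. By Lemma~\ref{L:fontaine}, each $\sigma \in G_K^u$ fixes $\xi$. This means that $\calY$ has a $\sigma$-semilinear automorphism over $\calX_0$ which fixes $y_0$ and $y_1$ and is trivial on $\calY_k$. Since a connected pointed cover has no nontrivial automorphisms, this is the given action of $\sigma$. This proves the first assertion.

As $G$ acts faithfully on $\calY_k$, it follows that $G_K^u$ acts trivially on $G$, hence on $R$. The second assertion now follows from Lemma~\ref{L:inertia} with $P=1$.
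\end{proof}

\subsection{Thin components}

\begin{defn}
Put $Z := \calY_k/G$. The map $Z \to \calX_k$ is a universal homeomorphism, and we use it to identify components. For a component $w$ of $Z$, choose $W, D, P$ over $w$ as in Lemma~\ref{L:free} and put $U_w := W/D$. Then $U_w$ is open in $Z$, it corresponds to the part of $w$ in the smooth locus of $\calX_k$, and $W \to U_w$ is \'etale with group $D/P$.

If $w$ is new, then $U_w$ is the complement of some number $\nu_w \geq 1$ of points in $\PP^1_k$. We call a new component \emph{thin} if $\nu_w \leq 2$, and a \emph{tail} if $\nu_w = 1$.

A representation $M$ of $\Pi$ over $\FF$ defines a local system on the stack $[\calY_k/G]$. Let $\calM$ be its direct image on $Z$. This sheaf is $G_K$-equivariant, and $\calM|_{U_w}$ is the lisse sheaf attached to the representation $M^P$ of $D/P$.
\end{defn}

\begin{lemma} \label{L:cohomology}
For $M$ as above and any thin component $w_0$, we have
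\[
\sum_{w \text{ a tail}} \dim H^1_c(U_w, \calM) \leq (2g+1) \dim M, \qquad
\dim H^1_c(U_{w_0}, \calM) \leq (2g+2) \dim M.
\]
\end{lemma}
\begin{proof}
The specialization map $\pi_1(Y_{\Kbar}) \to \pi_1(\calY_k)$ is surjective \cite[Expos\'e~X, \S 2]{sga1}. Hence $\pi_1([\calY_k/G])$ is a quotient of $\Delta$, and is topologically generated by $2g$ elements. Since $H^1(Z, \calM)$ injects into $H^1([\calY_k/G], M)$, it has dimension at most $2g \dim M$. For $U$ open in $Z$, we have the exact sequence
\[
H^0(Z \setminus U, \calM) \to H^1_c(U, \calM) \to H^1(Z, \calM).
\]
Each connected component of $Z \setminus U$ contributes at most $\dim M$ to the first term. The complement of all the $U_w$ for $w$ a tail is connected, and the complement of $U_{w_0}$ has at most two connected components.
\end{proof}

Lemma~\ref{L:cohomology} does not directly bound the number of tails, because a given $\calM$ may have no cohomology on most of them. We get around this by letting $M$ depend on the component.

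\begin{lemma} \label{L:visible}
For each thin component $w$, there is a representation $M$ of $\Pi$ of uniformly bounded dimension such that $\calM|_{U_w}$ has a break greater than $2 - \nu_w$. If $w$ is a tail, we can also ensure that $H^1_c(U_w, \calM) \neq 0$.
\end{lemma}
\begin{proof}
Since $\calY_k$ is stable, $W$ has negative Euler characteristic. By \eqref{eq:gos}, the regular representation of $D/P$ has a break $s > 2 - \nu_w$ at some point. Let $Q/P$ be the corresponding ramification group, which is a nontrivial $p$-group. Apply Lemma~\ref{L:detect} to $P \subset Q \subset \GL(R)$ and compose with $\alpha$. This yields a representation $M_0$ of $\Pi$ of uniformly bounded dimension with $M_0^P \neq M_0^Q$. The sheaf $\calN := \calM_0|_{U_w}$ thus has a break at least $s$.

Take $M := M_0 \oplus \End(M_0)$. Since $M_0^P$ is a direct summand of $M_0$ as a representation of $D$, the sheaf $\calN \oplus \End(\calN)$ is a direct summand of $\calM|_{U_w}$. Suppose that $w$ is a tail and that $H^1_c(U_w, \End(\calN)) = 0$. Then every endomorphism of the local monodromy representation of $\calN$ at $\infty$ extends to $U_w$. Applying this to the projector onto the part with breaks greater than $1$, we get a nonzero direct summand of $\calN$ with all breaks greater than $1$. By \eqref{eq:gos}, $H^1_c(U_w, \calN) \neq 0$.
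\end{proof}

\begin{prop} \label{P:quotient}
After enlarging $K$, the group $G_K$ fixes every component of $\calX_k$ and every branch at a node, and $I_K$ acts trivially on $Z$.
\end{prop}
\begin{proof}
Let $w$ be a tail, and choose $M$ as in Lemma~\ref{L:visible}. By equivariance, $H^1_c(U_{w'}, \calM) \neq 0$ for every $w'$ in the $G_K$-orbit of $w$. By Lemma~\ref{L:cohomology}, this orbit has uniformly bounded size. By Lemma~\ref{L:small}(a), we may enlarge $K$ so that $G_K$ fixes every tail. We may also arrange that it fixes the vertices and oriented edges of the dual graph of $\calX_{0,k}$. The leaves of the attached trees are tails, so $G_K$ then acts trivially on the dual graph of $\calX_k$.

The group $I_K$ now acts $k$-linearly on each $U_w$. The action is trivial if $w$ is not new, because $\calX_0$ is defined over $\frako_K$. It is also trivial if $w$ is new and $\nu_w \geq 3$. If $w$ is thin, choose $M$ as in Lemma~\ref{L:visible}. By Lemma~\ref{L:cohomology} and \eqref{eq:gos}, $\Sw(\calM|_{U_w})$ is uniformly bounded. By Lemma~\ref{L:symmetry}, so is the order of the image of $I_K$ in $\Aut(U_w)$. The kernel is normal in $G_K$, so Lemma~\ref{L:small}(b) treats all thin components at once.
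\end{proof}

\subsection{Uniform stable reduction}

\begin{theorem} \label{T:stable}
After enlarging $K$, the following statements hold.
\begin{enumerate}
\item[(a)] For every $\rho \in \calS$, the curve $Y$ has stable reduction over $K$, and the action of $G$ is defined over $K^{\ur}$.
\item[(b)] Only finitely many models $\calX$ of $X_{K^{\ur}}$ occur as $\rho$ runs over $\calS$.
\end{enumerate}
\end{theorem}
\begin{proof}
Enlarge $K$ as in Propositions~\ref{P:conductor} and~\ref{P:quotient}. Each $U_w$ then descends to a curve over $\FF_q$ of genus at most $g$ whose points at infinity are rational. By the Weil bounds, after an unramified extension of degree depending only on $g$, each $U_w$ has a point fixed by $G_K$.

Let $y \in W(k)$ lie over such a point, and let $H$ be its stabilizer in $\Pi$. By Lemma~\ref{L:free}, $H$ is an extension of $G_K$ by $P$. By Proposition~\ref{P:conductor}, for some uniform $u$ the subgroup $G_K^u \subset \Pi$ is contained in $H$ and is killed by $\alpha$. Let $K'$ be given by Lemma~\ref{L:inertia}; it depends neither on $\rho$ nor on $w$. For $\sigma \in I_{K'}$, choose $\gamma \in G$ with $\gamma \sigma \in H$. Then $\alpha(\gamma) = \alpha(\gamma\sigma) \in \alpha(P)$, so $\gamma \in P$ and $\sigma$ fixes $y$. Thus $\sigma$ is an automorphism of the \'etale cover $W \to U_w$ with a fixed point, and so is trivial on $W$. As $\sigma$ commutes with $G$, it is trivial on all components over $w$.

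Hence $I_{K'}$ acts trivially on $\calY_k$. The Galois group of the minimal extension of $\breve{K}'$ over which $Y$ has stable reduction acts faithfully on $\calY_k$ \cite[Theorem~10.4.44]{liu}, so this extension is trivial. Replacing $K$ with $K'$, we obtain (a).

Now $\calX$ is a semistable model over the integers of $K^{\ur}$. Each component $w$ defines a divisorial valuation which is fixed by $G_K$ and has $\varpi$ as a uniformizer. Starting from the minimal regular model of $X$, blow up the center of $w$ repeatedly until $w$ appears as a component. No center is a node, since $\varpi$ is a uniformizer for $w$. So every center is a smooth $\FF_q$-point of the special fiber. Each blowup raises by $1/e_K$ the order of vanishing along $w$ of a local generator of $\omega_{\calX_0}$, viewed as a section of the new dualizing sheaf. The final order is at most $E_W \leq c$, so there are at most $ce_K$ blowups. Thus $w$ belongs to a uniform finite set of valuations. A normal model is determined by the valuations of its components, which proves (b).
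\end{proof}

\subsection{The main theorem}
\label{subsec:cover}

We now drop Hypothesis~\ref{H:proper}. Recall that a curve is \emph{hyperbolic} if its Euler characteristic is negative; every curve has a dense open subset with this property.

\begin{theorem} \label{T:cover}
Let $X$ be a hyperbolic curve over $K$ and let $n$ be a positive integer. There is a connected finite \'etale Galois cover $Y^* \to X_{\Kbar}$, whose smooth compactification has genus at least $2$ and stable model $\calY^*$, with the following property. For every $K$-invariant representation $\rho\colon \pi_1(X_{\Kbar}) \to \GL_n(\FF)$, the restriction of $\rho$ to $\pi_1(Y^*)$ factors through $\pi_1(\calY^*_k)$.
\end{theorem}
\begin{proof}
Let $\calS_n$ be the set of these representations; it stays fixed when we enlarge $K$. Finite morphisms extend to stable models, so the property in question passes to further covers. We therefore need not arrange for $Y^*$ to be Galois.

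We first reduce to the proper case. Enlarge $K$ so that the points at infinity are rational, and let $\gamma$ generate the inertia group at one of them. The set of eigenvalues of $\rho(\gamma)$ is stable under the cyclotomic action of $G_K$. Hence an eigenvalue of order $m$ satisfies $[K(\mu_m):K] \leq n$, which bounds $m$. The unipotent part of $\rho(\gamma)$ has order at most $\ell n$. So the order of $\rho(\gamma)$ divides some $m_0$ independent of $\rho$. As $X$ is hyperbolic, it has a connected finite \'etale cover of genus at least $2$ whose ramification indices at infinity are divisible by $m_0$. We may replace $X$ with the compactification of this cover.

After enlarging $K$, Hypothesis~\ref{H:proper} holds (with $2n$ in place of $n$) for
\[
\calS := \calS_n \cup \{\rho \oplus \rho' : \rho, \rho' \in \calS_n\}.
\]
Enlarge $K$ as in Theorem~\ref{T:stable}. For each of the finitely many models $\calX$, \emph{mark} all nodes of $\calX_k$ and one smooth closed point on each component. To each marked point $\zeta$ we attach at most two \emph{test points} in $X(K^{\ur})$ reducing to $\zeta$, in such a way that the following holds.
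\begin{quote}
$(*)$ Suppose that an element of $\calS$ gives rise to $\calX$, and that $\eta \in \calY_k$ lies over $\zeta$ and has stabilizer $S \neq 1$ in $G$. Then for one of the test points $z$, the group $I_K$ acts transitively on the $\#S$ points of $f^{-1}(z)$ which reduce to $\eta$.
\end{quote}
If $\zeta$ is smooth, choose an \'etale coordinate $t$ vanishing at $\zeta$, and take the points $t=0$ and $t = \varpi$. In a coordinate $t'$ at $\eta$, we have $t = \phi(t')$ for some $\phi \in \breve{\frako}[[t']]$ of Weierstrass degree $\#S$. One of $\phi$ and $\phi - \varpi$ has a uniformizer as its constant term, and so is a unit times an Eisenstein polynomial. If $\zeta$ is a node, choose \'etale local coordinates with $ts = \varpi^m$, and take the point $t = \varpi$ if $m \geq 2$. At $\eta$ we have coordinates with $t's' = \varpi^{m/\#S}$, where $m/\#S$ is an integer and $t$ is a unit times $(t')^{\#S}$. So $S \neq 1$ forces $m \geq 2$, and the fiber over $t = \varpi$ is totally ramified. This establishes $(*)$.

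Let $T$ be the finite set of all test points; after an unramified extension, $T \subseteq X(K)$. For $z \in T$, let $J_z(\rho)$ be the kernel of the action of $I_K$ on $f^{-1}(z)$. As $I_K$ acts trivially on $G$, this is also the kernel of its action on the stalk $R_z$. By Proposition~\ref{P:conductor} and Lemma~\ref{L:inertia}, $J_z(\rho)$ contains a uniform open subgroup of $I_K$. Hence the tuple $(J_z(\rho))_{z \in T}$ takes only finitely many values on $\calS_n$.

Suppose that $\rho, \rho' \in \calS_n$ give the same tuple. Write $Y, Y', Y''$ for the covers attached to $\rho$, $\rho'$, $\rho \oplus \rho'$, with groups $G$, $G'$, and $G'' \subseteq G \times G'$. We claim that $\Gamma := \ker(G'' \to G')$ acts freely on $\calY''_k$. By Lemma~\ref{L:free}, stabilizers are constant along each component of the smooth locus. It thus suffices to consider a point $\eta$ over a marked point. Suppose that $\gamma \in \Gamma$ is nontrivial and fixes $\eta$. By $(*)$, there are $z \in T$, a point $y \in Y''(\Kbar)$ over $z$, and $\sigma \in I_K$ with $\sigma y = \gamma y$. Then $\sigma$ fixes the image of $y$ in $Y'$ and commutes with $G'$, so $\sigma \in J_z(\rho') = J_z(\rho)$. Hence $\gamma$ fixes the image of $y$ in $Y$, and so has trivial image in $G$ as well as in $G'$. This contradiction proves the claim.

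It follows that $\calY'' \to \calY''/\Gamma$ is \'etale, so that $\calY''/\Gamma$ is the stable model $\calY'$ of $Y'$. The restriction of $\rho$ to $\pi_1(Y'_{\Kbar})$ factors through $\Gamma$, and hence through $\pi_1(\calY'_k)$. To conclude, choose one $\rho'$ for each value of the tuple, and let $Y^*$ dominate the resulting finitely many covers $Y'_{\Kbar}$.
\end{proof}

\begin{remark}
The cover $Y^*$ constructed above depends on $\ell$, notably through the integer $b$ in the proof of Lemma~\ref{L:detect}. We do not know whether, for $X$ proper, one cover works for all $\ell \neq p$.
\end{remark}

\section{Applications}

In this section we pass to coefficients in $\Ql$. Unless stated otherwise, $X$ is a hyperbolic curve over $K$, $\Delta := \pi_1(X_{\Kbar})$, and $Y^*$ is the cover given by Theorem~\ref{T:cover} for the integer $n$.

\subsection{Simultaneous semistable reduction}

\begin{defn} \label{D:admissible}
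The \emph{pointed stable model} of a hyperbolic curve over $\Kbar$ is the stable model of its compactification with the points at infinity marked. A finite \'etale cover of the curve is \emph{admissible} if it extends to a Kummer \'etale cover of this model with its natural log structure. We use the following standard facts \cite{illusie-log, mochizuki, stix}.
\begin{enumerate}
\item[(a)] An admissible cover induces a finite morphism of pointed stable models. On each component of the special fiber, it is \'etale away from the nodes and marked points, and tamely ramified at these.
\item[(b)] Admissible covers are stable under composition, fiber products, and passage to subcovers. Galois covers of degree prime to $p$ are admissible.
\item[(c)] If the pointed stable model is defined over $\frako_K$, then every admissible cover has a model over the maximal tame extension of $K$ in which the fibers over $K$-rational points are split.
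\end{enumerate}
\end{defn}

\begin{theorem} \label{T:admissible}
For every $K$-invariant representation $\rho\colon \Delta \to \GL_n(\Ql)$, every finite quotient of $\rho(\pi_1(Y^*))$ corresponds to an admissible cover of $Y^*$.
\end{theorem}
\begin{proof}
We may conjugate $\rho$ to take values in the ring of integers of a finite extension of $\QQ_\ell$. Its semisimplified reduction $\overline{\rho}$ is $K$-invariant by the Brauer--Nesbitt theorem. By Theorem~\ref{T:cover}, the cover $Y_1 \to Y^*$ defined by $\overline{\rho}$ is \'etale over the pointed stable model, hence admissible. Since $\rho(\pi_1(Y_1))$ is a pro-$\ell$ group, Definition~\ref{D:admissible}(b) gives the claim.
\end{proof}

\subsection{Finiteness up to local equivalence}

\begin{defn}
Let $x$ be a point of the Berkovich space attached to $X_{\CC_p}$. Its \emph{decomposition group} $D_x \subseteq \Delta$, defined up to conjugacy, is the image of the absolute Galois group of its completed residue field. Two representations of $\Delta$ over $\Ql$ are \emph{locally equivalent} if their characters agree on $D_x$ for every $x$.
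\end{defn}

We use the finiteness theorem over finite fields in the following form \cite[Theorem~2.1]{esnault-kerz}: on a fixed smooth curve over a finite field, there are up to twist only finitely many irreducible tame lisse $\Ql$-Weil sheaves of given rank.

\begin{theorem} \label{T:finite}
The $K$-invariant representations $\Delta \to \GL_n(\Ql)$ form finitely many local equivalence classes.
\end{theorem}
\begin{proof}
Let $y_1,\dots,y_r$ be the Berkovich points of $Y^*$ given by the components of the special fiber of its pointed stable model, and let $x_i$ be the image of $y_i$ in $X$. Let $W_i$ be the $i$-th component with its nodes and marked points removed. Enlarge $K$, keeping the same set of representations, so that the model and the $W_i$ are defined over $\frako_K$ and $\FF_q$.

By Theorem~\ref{T:admissible} and Definition~\ref{D:admissible}(a), the restriction of $\rho$ to $D_{y_i}$ defines a tame lisse sheaf on $W_{i,k}$. The arithmetic decomposition group of $y_i$ contains a lift of Frobenius, and conjugation by this lift preserves the class of $\rho$. So this sheaf is isomorphic to its Frobenius pullback. Its irreducible constituents thus come from Weil sheaves over $\FF_{q^{n!}}$, and belong to a finite set independent of $\rho$. Since $D_{y_i}$ has finite index in $D_{x_i}$, Frobenius reciprocity leaves only finitely many possibilities for the character of $\rho|_{D_{x_i}}$.

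Suppose that the characters of $\rho$ and $\rho'$ agree on $D_{x_1},\dots,D_{x_r}$, and let $\gamma \in D_x$ for some $x$. Choose a lattice in $\rho \oplus \rho'$ and an integer $m$. Let $Y_m \to X_{\Kbar}$ be the Galois cover defined by the kernel of the action of $\pi_1(Y^*)$ on this lattice modulo $\ell^m$. It is admissible over $Y^*$. The image of $\gamma$ in its Galois group fixes a Berkovich point of $Y_m$, and hence the specialization of this point to the pointed stable model. As in Lemma~\ref{L:free}, $\gamma$ cannot exchange the branches at a node, so it stabilizes a component of the special fiber. By Definition~\ref{D:admissible}(a), this component lies over some $y_i$. Thus $\gamma$ is conjugate in $\Gal(Y_m/X_{\Kbar})$ to the image of an element of $D_{x_i}$, and the traces of $\rho(\gamma)$ and $\rho'(\gamma)$ are congruent modulo $\ell^m$. As $m$ is arbitrary, they are equal.
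\end{proof}

\begin{example} \label{exa:mumford}
One cannot replace local equivalence with isomorphism, even for irreducible representations. Let $X$ be a split Mumford curve of genus $g \geq 2$. Its uniformization gives a surjection from $\pi_1(X)$ onto the free profinite group of rank $g$, which is surjective on $\Delta$ and kills every $D_x$. This group has uncountably many irreducible representations of each dimension. They are all $K$-invariant and locally equivalent to a trivial representation.
\end{example}

\subsection{A uniform monodromy theorem}

Grothendieck's monodromy theorem says that an open subgroup of $I_K$ acts unipotently on any given $\ell$-adic representation of $G_K$. When the coefficient field is unbounded, the dimension alone does not control this subgroup. For stalks of geometrically irreducible local systems it does, once we pass to endomorphisms to discount twists by characters of $G_K$.

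\begin{theorem} \label{T:monodromy}
Let $V$ be a smooth geometrically connected variety over $K$, let $z \in V(K)$, and let $n$ be a positive integer. There is a finite extension $K'/K$ such that $I_{K'}$ acts unipotently on $\End(\calL_z)$ for every geometrically irreducible lisse $\Ql$-sheaf $\calL$ of rank $n$ on $V$.
\end{theorem}
\begin{proof}
We may assume that $V$ is affine of positive dimension. Choose a smooth projective compactification with normal crossings boundary, and a smooth complete intersection curve through $z$ transverse to the boundary. By the Lefschetz theorem \cite[Theorem~1.1]{esnault-kindler}, the geometric fundamental group of its intersection with $V$ surjects onto that of $V$. After removing some points, we may thus assume that $V = X$ is a hyperbolic curve.

Choose $K_1/K$ finite so that $Y^*$ and its pointed stable model are defined over $K_1$ and the points of $Y^*$ over $z$ are $K_1$-rational. Choose a $\pi_1(X)$-stable lattice in $\calL_z$, and define the Galois covers $Y_m \to X_{\Kbar}$ as in the proof of Theorem~\ref{T:finite}. With a base point over $z$, each $Y_m$ descends to $K_1$. By Theorem~\ref{T:admissible} and Definition~\ref{D:admissible}(c), $I_{K_1}^w$ fixes every point of $Y_m$ over $z$. It therefore acts trivially on $\Gal(Y_m/X_{\Kbar})$ for all $m$. That is, its action on $\calL_z$ commutes with that of $\Delta$, and so is scalar by Schur's lemma.

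The action of $I_{K_1}$ on $\End(\calL_z)$ is thus tame. Let $q_1$ be the cardinality of the residue field of $K_1$. A topological generator of tame inertia is conjugate to its $q_1$-th power, so its eigenvalues have order dividing $q_1^{(n^2)!}-1$. We may take $K'/K_1$ to be any extension with this ramification index.
\end{proof}

\end{document}
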